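# Exact entropy asymptotics for convex functions, convex bodies and lattice polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the work of Dudley and Bronshtein, the metric entropy of classes of convex sets and functions has been known only up to constant factors. We prove that it has an exact first-order asymptotic, equal to a universal constant times the maximum of an explicit curvature integral over the class. The same argument gives, in every dimension, the logarithmic asymptotics of the number of lattice polytopes in a dilated convex body (Vershik's problem) and of the probability that many random points are in convex position (Sylvester's problem). It also shows that typical polytopes in both models are close to bodies of maximal affine surface area. These results on polytopes were previously known in the plane.

## 1. Background and results

Throughout, $d\ge1$ and $n=d+1$. Functions live on $\mathbb R^d$ and sets in $\mathbb R^n$. For a convex function $f$, $D^2f$ is the Alexandrov Hessian, which exists almost everywhere. For a convex body $K$, let $\mathcal K(K)$ be the space of its nonempty compact convex subsets, with the Hausdorff metric.

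### 1.1 Covering numbers

Let $M(\mathcal F,\epsilon;L_q)$ be the least number of closed $\epsilon$-balls of $L_q$ that cover $\mathcal F$. By $L_\infty$ we mean the bounded functions with the supremum norm. For a convex body $\Omega\subset\mathbb R^d$, let $\mathcal C_p(\Omega)$ be the class of convex functions on its interior with $\|f\|_p\le1$.

Bronshtein [9], improving on Dudley [11], proved that the entropy $\log M$ has order $\epsilon^{-d/2}$ for convex subsets of a ball in $\mathbb R^n$. He proved the same for uniformly bounded, uniformly Lipschitz convex functions in $L_\infty$. Dryanov [10] and Guntuboyina and Sen [14] removed the Lipschitz condition for $q<\infty$. Guntuboyina [13] proved
$$\log M(\mathcal C_p(\Omega),\epsilon;L_q)\asymp\epsilon^{-d/2}\qquad(1\le q<p\le\infty)\tag{1}$$
for boxes. Gao and Wellner [12] proved (1) whenever
$$\Omega\text{ is a polytope,}\qquad\text{or}\qquad \frac1q-\frac1p>\frac{d-1}{d},\tag{2}$$
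and showed that it can fail otherwise. To my knowledge, convergence of $\epsilon^{d/2}\log M$ was not known in any of these cases. Put
$$I_q(f)=\Big(\int_\Omega(\det D^2f)^{\frac q{2q+d}}\Big)^{\frac{2q+d}{2q}}.$$

**Theorem 1.** *Let $1\le q<p\le\infty$ and assume (2). There is a constant $\kappa_{d,q}\in(0,\infty)$, depending only on $d$ and $q$, such that*
$$\lim_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal C_p(\Omega),\epsilon;L_q)=\kappa_{d,q}\max_{f\in\mathcal C_p(\Omega)}I_q(f).$$
*More generally, give $\mathcal C_p(\Omega)$ the $L_q$ topology and let $\mathcal F$ be a nonempty subset. If $\mathcal F$ is closed, the upper limit of $\epsilon^{d/2}\log M(\mathcal F,\epsilon;L_q)$ is at most $\kappa_{d,q}\sup_{\mathcal F}I_q$. If $\mathcal F$ is open, the lower limit is at least this number.*

Thus the functions outside any neighbourhood of the maximizers of $I_q$ need only an exponentially small fraction of the balls.

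For sets we use Kolmogorov's intrinsic definition: $M(\mathcal K,\epsilon)$ is the least number of families of Hausdorff diameter at most $2\epsilon$ that cover $\mathcal K$. Let $h_L$ be the support function of $L$. Let $r_L$ be the product of its principal radii of curvature, defined almost everywhere on $S^d$. As in [13], $\mathcal K_p(R)$ is the class of compact convex sets with $\|h_L\|_p\le R$, for the uniform probability measure on $S^d$.

**Theorem 2.** *There is $\kappa_{d,\infty}\in(0,\infty)$ such that, for every convex body $K\subset\mathbb R^n$,*
$$\lim_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal K(K),\epsilon)=\kappa_{d,\infty}\sup_{L\in\mathcal K(K)}\int_{S^d}\sqrt{r_L(v)}\,dv .$$
*For every $1\le p\le\infty$, the corresponding limit for $\mathcal K_p(R)$ equals $\kappa_{d,\infty}|S^d|R^{d/2}$.*

### 1.2 Counting polytopes

The affine surface area $\operatorname{as}(L)$ is the integral over $\partial L$ of the Gauss curvature to the power $1/(n+1)$. It is zero if $L$ has empty interior. It is upper semicontinuous (Lutwak; see [17, §10.5]), so the maximum
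$$\operatorname{as}^*(K)=\max_{L\in\mathcal K(K)}\operatorname{as}(L)$$
is attained on a compact set $\operatorname{Max}(K)$. Put $\theta=(n-1)/(n+1)$.

Vershik [19] asked for the number and typical shape of convex lattice polytopes in a large box. In the plane this was answered by Bárány [1], Sinai [18] and Vershik [19], and for all convex bodies by Bárány [2]. For $n\ge3$, the order of the logarithm of the number is known from Bárány and Vershik [7]. Precise asymptotics are known for the subclass of zonotopes [6, 8].

**Theorem 3.** *For each $n\ge2$ there is $c_n\in(0,\infty)$ with the following property. Let $K\subset\mathbb R^n$ be a convex body, and let $\mathcal P_m(K)$ be the set of convex polytopes with vertices in $K\cap m^{-1}\mathbb Z^n$. Then*
$$\lim_{m\to\infty}m^{-n\theta}\log\#\mathcal P_m(K)=c_n\operatorname{as}^*(K).$$
*For each $\delta>0$ there is $c>0$ such that, for large $m$, all but a fraction $\exp(-cm^{n\theta})$ of these polytopes are within distance $\delta$ of $\operatorname{Max}(K)$.*

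Let $p(N,K)$ be the probability that $N$ independent uniform points of $K$ are in convex position. Bárány proved that $N^{2/(n-1)}p(N,K)^{1/N}$ converges when $n=2$ [3], and that it stays between two positive constants in every dimension [4]. See [5, §2] for the obstacles in higher dimensions.

**Theorem 4.** *For each $n\ge2$ there is $c_n'\in(0,\infty)$ such that, for every convex body $K\subset\mathbb R^n$,*
$$\lim_{N\to\infty}N^{2/(n-1)}p(N,K)^{1/N}=c_n'\,\frac{\operatorname{as}^*(K)^{1/\theta}}{|K|}.$$
*For each $\delta>0$ there is $c>0$ such that, for large $N$ and conditionally on convex position, the convex hull is within distance $\delta$ of $\operatorname{Max}(K)$ with probability at least $1-e^{-cN}$.*

The universal constants are defined by superadditive limits, and we do not evaluate them in closed form. We also do not decide whether $\operatorname{Max}(K)$ is always a single body for $n\ge3$. When it is, Theorems 3 and 4 give a deterministic limit shape. For example, $\operatorname{Max}(K)=\{K\}$ for ellipsoids, by the affine isoperimetric inequality.

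### 1.3 Method

Section 2 reduces all four problems to counting local perturbations of a quadratic function. Section 3 solves that problem by superadditivity. For lattices we first treat a random lattice, and then transfer the result to every lattice. Sections 4 and 5 deduce the theorems.

Several tools are borrowed. Patching with quadratics follows Ludwig and Reitzner [16]. The sets $S_x$ below are versions of Macbeath regions, and the use of the logarithmic Laplace transform comes from Klartag [15]. Weighted covers come from rate–distortion theory. The transfer between lattices is a form of Margulis's thickening argument.

## 2. From quadratics to all convex functions

Fix $q\in[1,\infty]$. Put $\alpha=q/(2q+d)$, with $\alpha=1/2$ if $q=\infty$, and
$$A(f,E)=\int_E(\det D^2f)^\alpha .$$
This is finite on compact subsets of an open domain, because $\det D^2f$ is locally integrable.

A *quadratic* is a polynomial of degree two with positive definite Hessian. For a quadratic $u$ and a convex body $B$, let $\mathcal D(u,B)$ be the set of convex functions on $\mathbb R^d$ that equal $u$ outside a compact subset of $\operatorname{int}B$. Subtracting the tangent plane at a point of $\partial B$ shows that
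$$|g-u|\le\|D^2u\|(\operatorname{diam}B)^2\qquad(g\in\mathcal D(u,B)).\tag{3}$$
So $\mathcal D(u,B)$ is uniformly bounded and uniformly Lipschitz on bounded sets.

A *partition function* assigns a number $Z_t(\mathcal F,E)\in[1,\infty]$ to each $t>0$, each compact $E\subset\mathbb R^d$, and each nonempty family $\mathcal F$ of convex functions defined near $E$. It must satisfy two rules.

**(A)** If $E\subset E_1\cup\dots\cup E_k$, then $Z_t(\mathcal F,E)\le\prod_iZ_t(\mathcal F,E_i)$.

**(B)** Let $E_1,\dots,E_k\subset E$ be disjoint. Suppose that for every choice of $g_i\in\mathcal F_i$, some $g\in\mathcal F$ agrees with $g_i$ near $E_i$ for all $i$. Then $Z_t(\mathcal F,E)\ge\prod_iZ_t(\mathcal F_i,E_i)$.

Write $F_t(u,B)=\log Z_t(\mathcal D(u,B),B)$. Convexity is a local property, so (B) gives
$$F_t(u,B)\ge\sum_iF_t(u,B_i)\qquad\text{for disjoint convex bodies }B_i\subset B.\tag{4}$$
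We say that the *quadratic law* holds with constant $\gamma$ if

**(C)** $t^{-1}F_t(u,B)\to\gamma A(u,B)$ as $t\to\infty$, for every quadratic $u$ and every ellipsoid $B$.

Let $f$ be convex on an open convex set $O$. Let $\mathcal N(f,\delta)$ be the set of convex $g$ on $O$ with $|g-f|\le\delta$. Let $\mathcal N_E(f,\delta)$ consist of those $g\in\mathcal N(f,\delta)$ that equal $f$ outside a compact subset of $\operatorname{int}E$.

**Theorem 5.** *Assume (A), (B) and (C). For every compact $E\subset O$,*
$$\lim_{\delta\to0}\limsup_{t\to\infty}t^{-1}\log Z_t(\mathcal N(f,\delta),E)\le\gamma A(f,E),\tag{5}$$
*and for every $\delta>0$,*
$$\liminf_{t\to\infty}t^{-1}\log Z_t(\mathcal N_E(f,\delta),E)\ge\gamma A(f,\operatorname{int}E).\tag{6}$$

*Proof.* Let $U(E)$ be the left side of (5). By (A), $U$ is monotone and finitely subadditive. Fix a compact neighbourhood $V\subset O$ of $E$.

**Step 1: comparison with a quadratic.** Let $B\subset O$ be an ellipsoid and let $E'\subset\operatorname{int}B$ be compact. Suppose a quadratic $u$ satisfies $u<f$ on $E'$ and $u>f$ on $\partial B$. Then
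$$U(E')\le\gamma A(u,B).\tag{7}$$
Indeed, for small $\delta$ every $g\in\mathcal N(f,\delta)$ satisfies the same strict inequalities. The function equal to $\max(g,u)$ on $B$ and to $u$ elsewhere lies in $\mathcal D(u,B)$ and agrees with $g$ near $E'$. Now apply (B) and (C).

**Step 2: small sets contribute little.** We prove that
$$U(E')\le C|E'|^{1-\alpha}\qquad\text{for compact }E'\subset E,\tag{8}$$
with $C$ independent of $E'$.

Let $\phi$ be the supremum of the supporting affine functions of $f+|x|^2$ at points of $V$. It is convex and Lipschitz on $\mathbb R^d$, and equals $f+|x|^2$ on $V$. For small $h>0$ put
$$S_x=\{y:\phi(x+y)+\phi(x-y)-2\phi(x)\le h\}.$$
If $x$ is within $\sqrt h$ of $E$, then $S_x$ is a symmetric convex body contained in the ball of radius $\sqrt h$. It contains a ball of radius $ch$. Constants in this step do not depend on $h$ or $x$.

Choose $p_0\in\partial\phi(x)$ and put $\psi(y)=\phi(x+y)-\phi(x)-p_0\cdot y$. Then $0\le\psi\le h$ on $S_x$. If $z\in x+\frac12S_x$, the second difference of $\phi$ at $z$ is therefore at most $2h$ on $\frac12S_x$. By convexity, $\frac14S_x\subset S_z$. Applying this also with $x$ and $z$ exchanged gives
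$$\tfrac14S_x\subset S_z\subset4S_x\qquad(z\in x+\tfrac18S_x).\tag{9}$$

We next show that
$$\int_{\operatorname{dist}(x,E)\le\sqrt h}h^d|S_x|^{-2}\,dx\le C.\tag{10}$$
Let $\phi^*$ be the Legendre transform of $\phi$, whose domain is bounded. Put
$$\Gamma_x(p)=\phi(x)+\phi^*(p)-p\cdot x\ge0,\qquad D_x=\{p:\Gamma_x(p)\le h\}.$$
Let $y\in\partial S_x$. After a change of sign we may assume $\psi(y)\ge h/2$. Take $p_1\in\partial\phi(x+y)$ and put $w=(p_1-p_0)\cdot y$. Then $w\ge\psi(y)\ge h/2$, while $\Gamma_x(p_1)=w-\psi(y)\le w$ and $\Gamma_x(p_0)=0$. By convexity, the point $p=p_0+\frac h{2w}(p_1-p_0)$ lies in $D_x$, and $(p-p_0)\cdot y=h/2$.

Hence $D_x-D_x\supset\frac h2S_x^\circ$, where $S_x^\circ$ is the polar body. John's theorem gives $|D_x-D_x|\le C|D_x|$ and $|S_x||S_x^\circ|\ge c$. Therefore $|D_x|\ge ch^d/|S_x|$.

Now let
$$\Phi(x)=h\log\int e^{(p\cdot x-\phi^*(p))/h}\,dp .$$
The probability density proportional to $e^{-\Gamma_x/h}$ has mean $\nabla\Phi(x)$ and covariance $hD^2\Phi(x)$. It is bounded by $e/|D_x|$. By Chebyshev's inequality, half of its mass lies in an ellipsoid of volume $C\det(hD^2\Phi(x))^{1/2}$. Thus $|D_x|^2\le Ch^d\det D^2\Phi(x)$, and so
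$$h^d|S_x|^{-2}\le C\det D^2\Phi(x).$$
The map $\nabla\Phi$ is injective and takes values in a bounded set independent of $h$. Integration proves (10).

Put $c_0=1/(34\sqrt d)$. Choose a maximal family of points $x_i\in E'$ for which the sets $x_i+c_0S_{x_i}$ are disjoint. This family is finite. For any $x\in E'$, the set $x+c_0S_x$ meets some $x_i+c_0S_{x_i}$. Then (9) gives $S_x\subset16S_{x_i}$, so $x\in x_i+17c_0S_{x_i}$.

Choose centred ellipsoids $B_i$ with $B_i\subset S_{x_i}\subset\sqrt d\,B_i$. The sets $x_i+\frac12B_i$ cover $E'$. Write $B_i=\{b_i\le1\}$ with $b_i$ a quadratic form, and let $\ell_i$ support $f$ at $x_i$. The second differences of $f$ are at most those of $\phi$, so $0\le f-\ell_i\le h$ on $x_i+B_i$. Apply (7) on this ellipsoid with $u=\ell_i+h(4b_i(\cdot-x_i)-2)$, and then use (9):
$$U(x_i+\tfrac12B_i)\le Ch^{d\alpha}|B_i|^{1-2\alpha}\le C\int_{x_i+c_0S_{x_i}}(h^d|S_z|^{-2})^\alpha\,dz.$$
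Sum over $i$ and apply Hölder's inequality and (10). This gives
$$U(E')\le C\,|\{z:\operatorname{dist}(z,E')\le\sqrt h\}|^{1-\alpha}.$$
Letting $h\to0$ proves (8).

**Step 3: the upper bound.** Fix $\eta>0$. Almost every $x\in E$ is a Lebesgue point of $1_E(\det D^2f)^\alpha$ at which $f$ has a second-order Taylor polynomial $T$. For such $x$ put
$$u(y)=T(y)+\sigma\big(|y-x|^2-(1+\sigma)r^2\big).$$
On the closed ball $B=B(x,r)$ we have $u\le T-\sigma^2r^2$. On $\partial B(x,(1+\sigma)r)$ we have $u\ge T+\sigma^2r^2$. Since $f-T=o(r^2)$ on these sets, (7) applies for small $r$. Choosing $\sigma>0$ small first, we obtain, for all sufficiently small $r$,
$$U(B)\le\gamma A(f,E\cap B)+\eta|B|.$$
By Vitali's theorem there are finitely many disjoint such balls in $V$ whose interiors cover all of $E$ except a compact set of measure at most $\eta$. By (8),
$$U(E)\le\gamma A(f,E)+\eta|V|+C\eta^{1-\alpha}.$$
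This proves (5).

**Step 4: the lower bound.** Take $x\in\operatorname{int}E$ as in Step 3, with $D^2f(x)$ positive definite. Put
$$u(y)=T(y)-\sigma\big(|y-x|^2-(1-\sigma)r^2\big),\qquad B=B(x,r),\qquad B'=B(x,(1-\sigma)r).$$
For small $\sigma$ and then all sufficiently small $r$, the function $u$ is a quadratic with $u>f$ on $B'$ and $u<f$ on $\partial B$. Also $A(u,B')\ge(1-\eta)A(f,B)$.

Given $g\in\mathcal D(u,B')$, replace $f$ by $g$ on $B'$ and by $\max(f,u)$ on $B\setminus B'$. The result is convex, agrees with $g$ near $B'$, and agrees with $f$ near $\partial B$. By (3), it is within $\delta$ of $f$ if $r$ is small.

By Vitali's theorem, choose finitely many disjoint such balls $B_i\subset\operatorname{int}E$ with $\sum_iA(f,B_i)\ge A(f,\operatorname{int}E)-\eta$. The replacements in different balls can be made independently. By (B) and (C), the left side of (6) is at least $\gamma(1-\eta)(A(f,\operatorname{int}E)-\eta)$. ∎

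## 3. Three partition functions

From now on, $s=t^{1/(d\alpha)}$.

### 3.1 Definitions

**Weighted covers.** Put $e_q(x)=\exp(-x^q)$ for $q<\infty$, and $e_\infty=1_{[0,1]}$. Let $Z_t(\mathcal F,E)$ be the infimum of the total masses of finitely supported positive measures $\nu$ on $L_q(E)$ such that
$$\int e_q\big(s\|g-\varphi\|_{L_q(E)}\big)\,d\nu(\varphi)\ge1\qquad\text{for all }g\in\mathcal F.$$
The integrand decreases as $E$ grows and is multiplicative over disjoint unions. Taking product measures and pasting the functions $\varphi$ gives (A).

For (B), consider two sets $E_1,E_2$, with integrands $k_1,k_2$. An admissible $\nu$ satisfies
$$\int k_1(g_1,\varphi)k_2(g_2,\varphi)\,d\nu(\varphi)\ge1\qquad(g_1\in\mathcal F_1,\ g_2\in\mathcal F_2).$$
For fixed $g_2$, the measure $k_2(g_2,\cdot)\nu$ is admissible for $(\mathcal F_1,E_1)$, so its mass is at least $Z_t(\mathcal F_1,E_1)$. Hence $\nu/Z_t(\mathcal F_1,E_1)$ is admissible for $(\mathcal F_2,E_2)$. Iteration gives (B).

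An ordinary cover yields
$$Z_t\le M(\mathcal F,\epsilon;L_q(E))\,e^{(s\epsilon)^q}\quad(q<\infty),\qquad Z_t\le M(\mathcal F,1/s;L_\infty(E))\quad(q=\infty).\tag{11}$$

**Point configurations.** Here $q=1$, so $\alpha=1/(n+1)$ and $t=s^\theta$. Let $\mathfrak m_s$ be one of the following measures on the finite subsets of $\mathbb R^n$.

- *Poisson case:* on $N$-point sets, $s^N/N!$ times Lebesgue measure on ordered $N$-tuples. The empty set has mass one.
- *Lattice case:* counting measure on the finite subsets of $s^{-1/n}\Lambda$. Here $\Lambda$ is an affine unimodular lattice, that is, a translate of a lattice of covolume one.

For families $\mathcal S_i$ of finite sets, both measures satisfy
$$\mathfrak m_s\{S_1\sqcup\dots\sqcup S_k:S_i\in\mathcal S_i\}\le\prod_i\mathfrak m_s(\mathcal S_i),\tag{12}$$
with equality if the families live in disjoint regions. In the Poisson case this follows by summing over the ways to distribute the labels.

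An *extreme point* of a convex function is a point of its graph that is not the midpoint of a segment in the graph. This is a local notion. Let $Z_t(\mathcal F,E)$ be the $\mathfrak m_s$-measure of the family of finite sets $S\subset E\times\mathbb R$ that consist of extreme points of a single $g\in\mathcal F$. Rules (A) and (B) follow from (12). We use only Borel families $\mathcal F$, so the families of configurations are analytic and hence measurable. For the same reason, $Z_t$ is measurable in $\Lambda$.

For every box $W\subset\mathbb R^n$,
$$\limsup_{s\to\infty}s^{-\theta}\log\mathfrak m_s\{S\subset W\text{ in convex position}\}\le C_n|W|^\theta.\tag{13}$$
In the Poisson case, Bárány's bound [4] is $p(N,W)\le(CN^{-2/d})^N$. The measure is then at most
$$1+\sum_{N\ge1}(x/N)^{N/\theta}\le e^{x/\theta},\qquad x=(eCs|W|)^\theta.$$

In the lattice case we use the theorem of Bárány and Vershik [7]: up to lattice-preserving affine maps, there are at most $\exp(C_nV^\theta)$ full-dimensional lattice polytopes of volume at most $V$. The box contains $O(s)$ lattice points, and an affine map is determined by the images of $n+1$ affinely independent vertices. So each class has $O(s^{n+1})$ members in $W$. For large $s$, a lower-dimensional polytope in $W$ becomes full-dimensional after adding at most $n$ vertices from $W$, each outside the current affine hull. This costs another polynomial factor, and (13) follows.

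### 3.2 The quadratic law

**Proposition 6.** *Each of the three partition functions satisfies (C) with a constant $\gamma\in(0,\infty)$. In the lattice case, $\gamma$ does not depend on $\Lambda$.*

*Proof.* Let $G=SL_n(\mathbb R)\ltimes\mathbb R^n$. Let $X$ be the space of affine unimodular lattices, with its $G$-invariant probability measure $\mu$. In Steps 1–3 the lattice is random with law $\mu$. In the other two cases all quantities are deterministic.

**Step 1: scaling and bounds.** Let $P(x)=|x|^2/2$ and $Q_\lambda=[0,\lambda]^d$. For an axis-parallel cube $Q$ write $F(Q)=F_1(P,Q)$. A *$u$-cube* is a cube for the inner product $D^2u$. For every $u$-cube $R$,
$$F_t(u,R)\text{ has the same law as }F(Q_\lambda),\qquad\text{where }\lambda^d=tA(u,R).\tag{14}$$

To see this, let $T:Q_\lambda\to R$ be an affine bijection with positive determinant. The Hessian of $s(\det T)^{1/q}u\circ T$ is a multiple of the identity. Its determinant is $s^d(\det T)^{1/\alpha}\det D^2u=1$. So, for a suitable affine function $\ell$, the map
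$$g\mapsto s(\det T)^{1/q}g\circ T+\ell$$
sends $\mathcal D(u,R)$ onto $\mathcal D(P,Q_\lambda)$. It is an isometry from $s\|\cdot\|_{L_q(R)}$ to $\|\cdot\|_{L_q(Q_\lambda)}$. For $q=1$ it is induced by an affine map of $\mathbb R^n$ of determinant $s$. That map carries $\mathfrak m_s$ to $\mathfrak m_1$, in law in the lattice case. This proves (14).

There is a constant $C$ such that $F_t(P,Q_1)\le Ct$ for all large $t$. For covers, use (11) and Bronshtein's bound with $\epsilon=t^{-2/d}$. For configurations use (13); the threshold for $t$ may depend on $\Lambda$, but $C$ does not. By (14),
$$\mathbb P\big(F(Q_\lambda)\le C\lambda^d\big)\to1.\tag{15}$$

Define
$$\gamma=\sup_{\lambda>0}\lambda^{-d}\,\mathbb EF(Q_\lambda).$$
Then $\gamma>0$. For covers, two distinct members of $\mathcal D(P,Q_1)$ force $Z_t\ge2/(1+e^{-1})$ for large $t$. For configurations, add small multiples of a smooth bump function to $P$. The resulting functions are strictly convex, and their graphs sweep out a set with nonempty interior. So one-point configurations contribute with positive probability.

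**Step 2: mixing.** The maps
$$H_a(x,y)=(x+a,\ y+a\cdot x+|a|^2/2),\qquad a\in\mathbb R^d,$$
form a subgroup of $G$ isomorphic to $\mathbb R^d$. They preserve $y-P(x)$. Hence $F^{H_a\Lambda}(Q+a)=F^\Lambda(Q)$, where the superscript records the lattice. We check that this action on $X$ is mixing. The linear part $Y_a$ of $H_a$ tends to infinity in $SL_n(\mathbb R)$ as $a\to\infty$.

The space $X$ is fibred over $SL_n(\mathbb R)/SL_n(\mathbb Z)$, with fibres the tori $\mathbb R^n/\Lambda_0$. On functions that are constant on fibres, mixing is the Howe–Moore theorem. The orthogonal complement is invariant and consists of functions with mean zero on the fibres.

For $D\subset\mathbb R^n$, let $\Pi(D)$ be the projection that keeps, on each fibre, the Fourier modes with frequency in $D$. If $D$ is null, Siegel's mean value formula shows that almost every dual lattice has no nonzero vector in $D$. So for $\psi$ in the orthogonal complement, the finite measure $D\mapsto\|\Pi(D)\psi\|^2$ is absolutely continuous. If $\varphi$ and $\psi$ lie in the complement and have frequencies in a ball $D$, then
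$$|\langle\varphi\circ H_a,\psi\rangle|\le\|\varphi\|\,\|\Pi(D\cap Y_a^{\mathsf T}D)\psi\|\to0,$$
because $|D\cap Y_a^{\mathsf T}D|\to0$. Such functions are dense in the complement, so the action is mixing.

**Step 3: superadditivity.** Fix $l,\eta,b>0$. The cube $Q_\lambda$ contains a grid of $\lfloor\lambda/((1+\eta)l)\rfloor^d$ disjoint translates of $Q_l$. The average of $\min(F,b)$ over these translates tends in $L_2$ to $\mathbb E\min(F(Q_l),b)$. In the lattice case this follows from mixing. In the other cases all terms are equal, by (14).

By (4), it follows that $\mathbb P(\lambda^{-d}F(Q_\lambda)>c)\to1$ for every $c<\gamma$. Thus $\gamma<\infty$ by (15). The variables $\lambda^{-d}F(Q_\lambda)$ are nonnegative and have mean at most $\gamma$, so they converge to $\gamma$ in probability. By (14), $t^{-1}F_t(u,R)\to\gamma A(u,R)$ in probability for every $u$-cube $R$.

Let $B$ be an ellipsoid inside a $u$-cube $R$. Almost filling $B$ with finitely many disjoint $u$-cubes and using (4) gives the lower bound in (C). Almost filling $R\setminus B$ with disjoint $u$-cubes $R_i$ gives the upper bound, since
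$$F_t(u,B)+\sum_iF_t(u,R_i)\le F_t(u,R).$$
So (C) holds in probability. This completes the two deterministic cases.

**Step 4: from a random lattice to every lattice.** For quadratics $u_i$ and ellipsoids $B_i$, write $(u_1,B_1)\prec(u_2,B_2)$ if
$$B_1\subset\operatorname{int}B_2,\qquad u_2<u_1\text{ on }B_1,\qquad u_2>u_1\text{ on }\partial B_2.$$
In this situation, we claim that every $w\in G$ close enough to the identity maps each configuration admissible for $(\mathcal D(u_1,B_1),B_1)$ to one admissible for $(\mathcal D(u_2,B_2),B_2)$.

Choose an ellipsoid $B'\subset\operatorname{int}B_2$ with $B_1\subset\operatorname{int}B'$ and $u_2<u_1$ on $B'$. The functions $g\in\mathcal D(u_1,B_1)$ are uniformly bounded and uniformly Lipschitz on a large ball around $B_2$. So the following hold for $w$ near the identity, uniformly in $g$.

- Over a neighbourhood of $B_2$, the image under $w$ of the graph over this ball is the graph of a convex function $g^w$.
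- The image of the graph over $B_1$ lies over a compact subset of $\operatorname{int}B'$, and $g^w=u_1^w$ outside that subset.
- We have $u_2<u_1^w$ on $B'$ and $u_2>u_1^w$ on $\partial B_2$.

The function equal to $g^w$ on $B'$, to $\max(u_1^w,u_2)$ on $B_2\setminus B'$, and to $u_2$ elsewhere therefore lies in $\mathcal D(u_2,B_2)$. Affine maps preserve extreme points, so the claim follows.

Now fix a lattice $\Lambda$, a quadratic $u$, and an ellipsoid $B=\{b\le1\}$, where $b$ is a quadratic with minimum zero. For small $\sigma>0$ put
$$u_\pm=u\pm\sigma(b-1)-\sigma^2,\qquad B_\pm=\{b\le1\pm2\sigma\}.$$
Then $(u_-,B_-)\prec(u,B)\prec(u_+,B_+)$.

Let $w(z)=Yz+v$ be in $G$, and let $s\ge1$. The map $z\mapsto Yz+s^{-1/n}v$ sends $s^{-1/n}\Lambda$ onto $s^{-1/n}(w\Lambda)$, and it is at least as close to the identity as $w$ is. Apply the claim to this map and to its inverse. We obtain a neighbourhood $\mathcal W$ of the identity, **independent of $t$**, such that
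$$F_t^{w\Lambda}(u_-,B_-)\le F_t^\Lambda(u,B)\le F_t^{w\Lambda}(u_+,B_+)\qquad(w\in\mathcal W,\ t\ge1).$$
The set $\mathcal W\Lambda$ has positive $\mu$-measure. By Step 3, for every large $t$ it contains a lattice for which both $t^{-1}F_t(u_\pm,B_\pm)$ are within $\sigma$ of $\gamma A(u_\pm,B_\pm)$. Letting $t\to\infty$ and then $\sigma\to0$ proves (C) for $\Lambda$. ∎

## 4. Covering numbers

In this section $Z_t$ and $\gamma$ refer to weighted covers. For $q<\infty$ put $\beta=1+2q/d$ and
$$\Psi(a)=\sup_{\tau>0}(a\tau-\tau^\beta)=(\beta-1)(a/\beta)^{1/(2\alpha)}.$$
For $q=\infty$ put $\Psi(a)=a$. Define $\kappa_{d,q}=\Psi(\gamma)$, so that $\Psi(\gamma A)=\kappa_{d,q}A^{1/(2\alpha)}$.

**Proposition 7.** *For $f$ convex on $O$ and $E\subset O$ compact,*
$$\lim_{\delta\to0}\limsup_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal N(f,\delta),\epsilon;L_q(E))\le\Psi(\gamma A(f,E)),$$
*and for every $\delta>0$,*
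$$\liminf_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal N_E(f,\delta),\epsilon;L_q(E))\ge\Psi(\gamma A(f,\operatorname{int}E)).$$

*Proof.* Put $N=\epsilon^{-d/2}$. If $q<\infty$ and $t=\tau N$, then $(s\epsilon)^q=\tau^\beta N$. If $q=\infty$ and $t=N$, then $s\epsilon=1$. The lower bound follows from (6) and (11), optimizing over $\tau$ when $q<\infty$.

For the upper bound we use random covering. Suppose a probability measure gives mass at least $\rho$ to the $\epsilon$-ball around each $g\in\mathcal N(f,\delta)$. Fix $\sigma\in(0,1)$. By Bronshtein's bound, $\mathcal N(f,\delta)$ contains a $\sigma\epsilon$-net for $L_q(E)$ of size $e^{O(N)}$. By the union bound, the $\epsilon$-balls around $O(N/\rho)$ independent samples cover this net with positive probability. Hence
$$M(\mathcal N(f,\delta),(1+\sigma)\epsilon;L_q(E))=O(N/\rho).\tag{16}$$
For $q=\infty$, normalizing a nearly optimal measure gives $\rho\ge1/(2Z_N)$, and (5) finishes the proof.

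Let $q<\infty$ and put $\tau_j=j\sigma$. Choose $k$ with $(\gamma A(f,E)+1)\tau_k^{1-\beta}\le1$. Cut $E$ by a fine grid into compact pieces $E_i$, and choose numbers $a_i$ with
$$\gamma A(f,E_i)<a_i<k^{-\beta},\qquad a:=\sum_ia_i\le\gamma A(f,E)+\sigma.$$
Write $\Delta_i=\epsilon^{-q}\int_{E_i}|g-\varphi|^q$. By (5), for small $\delta$ and then all small $\epsilon$, there are probability measures $\nu_{ij}$, $1\le j\le k$, such that
$$\int e^{-\tau_j^\beta N\Delta_i}\,d\nu_{ij}(\varphi)>(1+\tau_jNa_i)\,e^{-\tau_jNa_i}\qquad\text{for all }g\in\mathcal N(f,\delta).$$
A random variable $\xi\ge0$ with $\mathbb P(\xi\le x)<e^{x-b}$ for all $x\in[0,b]$ satisfies $\mathbb Ee^{-\xi}\le(1+b)e^{-b}$. So for each $g$ there are numbers $x_{ij}\in[0,a_i\tau_j^{1-\beta}]$ with
$$\nu_{ij}(\Delta_i\le x_{ij})\ge\exp\big(-N(\tau_ja_i-\tau_j^\beta x_{ij})\big).\tag{17}$$

We claim that there are indices $j(i)$, depending on $g$, with
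$$\sum_ix_{i,j(i)}\le1,\qquad\sum_i\big(\tau_{j(i)}a_i-\tau_{j(i)}^\beta x_{i,j(i)}\big)\le\Psi(a)+\sigma(a+1).\tag{18}$$
Start with all $j(i)=k$. The first inequality then holds by the choice of $k$. Lower the indices by one, one at a time, in cyclic order. Stop when all equal $1$, or just before the first inequality would fail.

In the first case, the second sum is at most $\sigma a$. In the second case, all indices lie in $\{j,j+1\}$ for some $j<k$, and the first sum is at least $1-k^{-\beta}\sigma^{1-\beta}$. The second sum is then at most $\tau_{j+1}a-\tau_j^\beta+\sigma$. This proves (18).

Sample independently on each $E_i$ from $k^{-1}\sum_j\nu_{ij}$, and paste the samples. This distribution does not depend on $g$. By (17) and (18), we may take
$$\rho=c\exp\big(-N(\Psi(a)+\sigma(a+1))\big)$$
in (16), with $c>0$ independent of $\epsilon$. Let $\epsilon\to0$, then $\delta\to0$, then $\sigma\to0$. ∎

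### Proof of Theorem 1

The class $\mathcal C_p(\Omega)$ is uniformly bounded on compact subsets of $\operatorname{int}\Omega$ [12, 13]. It is therefore compact for locally uniform convergence. Since $q<p$, Hölder's inequality shows that this topology is the $L_q$ topology.

Let $\mathcal F$ be open and $f\in\mathcal F$. For $\rho<1$ close to $1$ and small $\delta$, we have $\mathcal N_E(\rho f,\delta)\subset\mathcal F$ for every compact $E\subset\operatorname{int}\Omega$. Apply Proposition 7, let $E$ exhaust $\operatorname{int}\Omega$, and let $\rho\to1$. This proves the lower bound. Together with (1), it shows that $I_q$ is bounded on $\mathcal C_p(\Omega)$.

For the upper bound, choose $q'\in(q,p)$ for which (2) still holds. For $W\subset\Omega$,
$$\|\cdot\|_{L_q(W)}\le|W|^{1/q-1/q'}\|\cdot\|_{L_{q'}(\Omega)}.$$
Apply (1) with $q'$ in place of $q$. For each $\eta\in(0,1)$ we obtain a compact $E\subset\operatorname{int}\Omega$ with
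$$\log M(\mathcal C_p(\Omega),\eta\epsilon;L_q(\Omega\setminus E))\le\eta\epsilon^{-d/2}\qquad\text{for small }\epsilon.$$
On $E$, apply Proposition 7 at radius $(1-\eta)\epsilon$, with $O$ relatively compact in $\operatorname{int}\Omega$. Paste the two covers. It follows that for every $f\in\mathcal C_p(\Omega)$ and every $c>\kappa_{d,q}I_q(f)$, some open neighbourhood $\mathcal U$ of $f$ satisfies
$$\limsup_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal U,\epsilon;L_q)\le c.$$
A finite subcover gives the upper bound for closed $\mathcal F$. The lower bound, applied to $\mathcal U$, gives $\kappa_{d,q}I_q\le c$ on $\mathcal U$. So $I_q$ is upper semicontinuous and attains its maximum. ∎

### Proof of Theorem 2

Take $q=\infty$ and write $J(L)=\int_{S^d}\sqrt{r_L}$. The Hausdorff distance is the supremum distance between support functions on $S^d$.

For $v_0\in S^d$, consider the convex function $f(x)=h_L(v_0+x)$ on $v_0^\perp$. With $\omega=\sqrt{1+|x|^2}$ and $v=(v_0+x)/\omega$, we have
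$$f(x)=\omega h_L(v),\qquad\det D^2f(x)=\omega^{-d-2}r_L(v),\qquad dv=\omega^{-d-1}dx.$$
Partition the sphere into finitely many small pieces with null boundaries, each lying in a chart where $\omega<1+\eta$. Let $f_j$ be the corresponding functions.

First enlarge the pieces slightly to compact sets $E_j$ in their charts. Covers in the charts combine into a cover of a Hausdorff neighbourhood of $L$. The sum $\sum_jA(f_j,E_j)$ can be made arbitrarily close to $J(L)$. Proposition 7 and compactness therefore give, for every compact family $\mathcal K$,
$$\limsup_{\epsilon\to0}\epsilon^{d/2}\log M(\mathcal K,\epsilon)\le\gamma\sup_{\mathcal K}J.\tag{19}$$

Next let $L\subset\operatorname{int}K$, and shrink the pieces slightly to disjoint compact sets $E_j$. Replace each $f_j$ by any $g_j\in\mathcal N_{E_j}(f_j,\delta)$. The resulting positively homogeneous function is locally convex on $\mathbb R^n\setminus\{0\}$, hence convex. For small $\delta$ it is the support function of a subset of $K$.

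A family of Hausdorff diameter at most $2\epsilon$ lies, in each chart, in a ball of radius $(1+\eta)\epsilon$. The argument that proved (B) for weighted covers thus gives
$$M(\mathcal K(K),\epsilon)\ge\prod_jZ_t(\mathcal N_{E_j}(f_j,\delta),E_j),\qquad t=((1+\eta)\epsilon)^{-d/2}.$$
By (6), the lower limit is at least $\gamma J(L)$. Shrinking $L$ towards an interior point of $K$ removes the restriction $L\subset\operatorname{int}K$. This proves the first assertion.

The class $\mathcal K_p(R)$ is closed and bounded [13, §5], hence compact. It contains all compact convex subsets of the centred ball of radius $R$. Let $S(L)$ be the total mass of the surface area measure of $L$. The Cauchy–Schwarz inequality and the inequality between surface area and mean width [17] give, for $L\in\mathcal K_p(R)$,
$$J(L)\le|S^d|^{1/2}S(L)^{1/2}\le|S^d|\Big(\frac1{|S^d|}\int_{S^d}h_L\Big)^{d/2}\le|S^d|R^{d/2}.$$
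Equality holds for the ball. The second assertion follows from (19) and the first. ∎

## 5. Polytopes

Now $Z_t$ and $\gamma$ refer to the Poisson case or to the lattice case with $\Lambda=\mathbb Z^n$. For $\mathcal K\subset\mathcal K(K)$ put
$$\Xi_s(\mathcal K)=\mathfrak m_s\{S\text{ in convex position}:\operatorname{conv}S\in\mathcal K\}.$$

**Proposition 8.** *For every nonempty closed $\mathcal K\subset\mathcal K(K)$,*
$$\limsup_{s\to\infty}s^{-\theta}\log\Xi_s(\mathcal K)\le\gamma\max_{L\in\mathcal K}\operatorname{as}(L).$$
*Moreover, $s^{-\theta}\log\Xi_s(\mathcal K(K))\to\gamma\operatorname{as}^*(K)$.*

*Proof.* Let $L$ be a convex body. Near each boundary point, in suitable orthonormal coordinates, $\partial L$ is the graph of the lower boundary function $f$ of $L$. We take the domain $O$ of $f$ to be a ball relatively compact in the interior of the projection of $L$. The graph over $E\subset O$ contributes exactly $A(f,E)$ to $\operatorname{as}(L)$. In the new coordinates, $\mathbb Z^n$ is another unimodular lattice. By Proposition 6, Theorem 5 applies in every such chart with the same $\gamma$.

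Cover $\partial L$ by finitely many graphs over closed balls, and partition it accordingly into patches with null boundaries.

*Upper bound.* Enlarge the patches slightly to graphs of $f_j$ over compact sets $E_j$. Do this so that the graphs over the interiors cover $\partial L$ and $\sum_jA(f_j,E_j)\le\operatorname{as}(L)+\eta$. If $L'$ is close enough to $L$, its lower boundary functions lie in $\mathcal N(f_j,\delta)$, and their graphs over the $E_j$ cover $\partial L'$. If $L'$ is a polytope, its vertices are extreme points of these functions. By (12), a small neighbourhood $\mathcal U$ of $L$ satisfies
$$\Xi_s(\mathcal U)\le\prod_jZ_t(\mathcal N(f_j,\delta),E_j).$$
By (5), for small $\delta$ this gives $\limsup s^{-\theta}\log\Xi_s(\mathcal U)\le\gamma(\operatorname{as}(L)+2\eta)$. If $L$ has empty interior, the same bound follows from (13) applied to a thin box. A finite subcover of $\mathcal K$ finishes the upper bound.

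*Lower bound.* Let $L\subset\operatorname{int}K$ be a convex body. Shrink the patches to disjoint compact graphs with $\sum_jA(f_j,\operatorname{int}E_j)\ge\operatorname{as}(L)-\eta$. For small $\delta$, the regions
$$\{(x,y):x\in E_j,\ |y-f_j(x)|\le\delta\}$$
are disjoint, lie in $K$, and meet $\partial L$ only in their own patches.

Replace each patch by the graph of any $g_j\in\mathcal N_{E_j}(f_j,\delta)$. The resulting solid is compact, connected and locally convex, hence convex by the Tietze–Nakajima theorem. The extreme points of $g_j$ over $E_j$ are extreme points of this solid. So unions of admissible configurations are in convex position, and the equality case of (12) gives
$$1+\Xi_s(\mathcal K(K))\ge\prod_jZ_t(\mathcal N_{E_j}(f_j,\delta),E_j).$$
Apply (6), taking for $L$ a slightly shrunken member of $\operatorname{Max}(K)$. ∎

### Proof of Theorem 3

With $s=m^n$, we have $\Xi_s(\mathcal K(K))=\#\mathcal P_m(K)$. Proposition 8 gives the limit, with $c_n=\gamma$.

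Let $\mathcal K_\delta$ be the closed set of members of $\mathcal K(K)$ at distance at least $\delta$ from $\operatorname{Max}(K)$. If it is nonempty, upper semicontinuity gives $\max_{\mathcal K_\delta}\operatorname{as}<\operatorname{as}^*(K)$. Proposition 8 applied to $\mathcal K_\delta$ gives the concentration statement. ∎

### Proof of Theorem 4

Put $p_N=p(N,K)$, $w_N(s)=(s|K|)^Np_N/N!$ and $a=\gamma\operatorname{as}^*(K)>0$. By Proposition 8,
$$\Xi(s):=\sum_{N\ge1}w_N(s)=\exp\big((a+o(1))s^\theta\big).$$
For $\lambda,\eta>0$, the terms with $N\ge(\theta a+\eta)s^\theta$ sum to at most
$$\Xi(e^\lambda s)\exp\big(-\lambda(\theta a+\eta)s^\theta\big).$$
For small $\lambda$ this is $o(\Xi(s))$. A small negative $\lambda$ handles the terms with $N\le(\theta a-\eta)s^\theta$ in the same way. Hence there are integers $N(s)\sim\theta as^\theta$ with $w_{N(s)}(s)=\exp((a+o(1))s^\theta)$. By Stirling's formula, along $N=N(s)$,
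$$N^{2/d}p_N^{1/N}\to e^{2/d}(\theta a)^{1/\theta}/|K|.\tag{20}$$

Deleting a point preserves convex position. The Loomis–Whitney inequality on the product space $K^{N+1}$ therefore gives $p_{N+1}^N\le p_N^{N+1}$. So $p_N^{1/N}$ is nonincreasing. Every large integer lies between two values of $N(s)$ whose ratio tends to one, so (20) holds along all integers. This proves the limit formula, with $c_n'=e^{2/d}(\theta\gamma)^{1/\theta}$.

Finally, take $s=(N/(\theta a))^{1/\theta}$. By (20), $w_N(s)=\exp((a+o(1))s^\theta)$. The conditional probability that the hull lies in $\mathcal K_\delta$ is at most $\Xi_s(\mathcal K_\delta)/w_N(s)$. By Proposition 8, this is at most $e^{-cN}$ for large $N$. ∎
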